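# Finiteness of Calabi–Yau 3-folds of Picard number greater than 58

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Calabi–Yau 3-fold of Picard number $\rho>58$ has a big divisor of volume at most $c\rho^3$, where $c$ is an absolute constant. Hence, up to flops, there are finitely many deformation families for each such $\rho$. With K. Xu's bound on the Picard number, there are finitely many in total. We assume nothing about fibrations, extremal rays or the topology of the 3-fold. The proof applies the Hodge–Riemann relations to a 4-fold in $X\times X$ which is very singular along the diagonal.

## 0. Introduction

We work over $\mathbb C$. A *Calabi–Yau 3-fold* is a smooth projective 3-fold $X$ with $K_X=0$ and $h^1(\mathcal O_X)=h^2(\mathcal O_X)=0$.

Nikulin and Shokurov [N] proved that if $\rho(X)>40$, then $X$ has a small extremal ray or a non-zero real nef class with cube zero. Their aim is explained in [N, Sect. 6]. A large Picard number should force an elliptic fibration, and elliptic Calabi–Yau 3-folds are birationally bounded by Gross [Gr]. So the finiteness problem of Reid and Yau should have a positive answer for large $\rho$.

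Boundedness is now known for fibered Calabi–Yau 3-folds [FHS], [EFGMS]. Wilson [W] and Li [Li] treat 3-folds with prescribed cubic form and second Chern class. Xu [X, Theorem 1.1] proved that $\rho(X)\le R$ for an absolute constant $R$. The examples of [KS] show that $R\ge 491$. These results leave open whether there are finitely many families with a given Picard number.

We prove this finiteness for $\rho>58$, without constructing a fibration.

**Theorem 0.1.** *There is an absolute constant $c$ such that every Calabi–Yau 3-fold $X$ with $\rho(X)>58$ has a big divisor of volume at most $c\,\rho(X)^3$. For each $\rho>58$, the Calabi–Yau 3-folds of Picard number $\rho$ form, up to flops, finitely many deformation families.*

Xu's theorem is used only to pass from this to the next statement.

**Theorem 0.1′.** *There are finitely many smooth projective families such that every Calabi–Yau 3-fold with $\rho>58$ is connected by flops to a fiber of one of them.*

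The main step is Basic Theorem 3.4.1. It says that if $\rho(X)>58$, then every polarization of volume $1$ gives bounded degree to some non-zero integral pseudoeffective class. If there is no such class, linear systems on $X\times X$ vanishing along the diagonal have very few base components (Sect. 3). The Hodge–Riemann relations on a member of such a system then give $\rho\le 4/t^3+c_2\cdot\alpha/t$, where $\alpha$ is the polarization and $t$ is the order of vanishing (Sect. 2). A count of sections shows that $t$ can be chosen to make the right side less than $59$. In Sect. 4 we deduce Theorem 0.1.

Several ingredients adapt known ideas. Lemma 1.2.1 is a quantitative form of the uniruledness of adjoint base loci [T], [BBP]. Lemma 3.1.2 uses the differentiation argument of [D] and [EKL]. Estimates for sections along the diagonal also occur in recent work on non-vanishing; see [J]. Sect. 4 combines Voronoi's construction of perfect forms with the polar transform of the volume from [LX].

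## 1. Base loci and rational curves of small degree

### 1.1. Reminding

Divisors may have real coefficients unless they are called integral. The divisor in Theorem 0.1 is integral.

*Volumes* [BFJ]. On a smooth projective $n$-fold, the volume is $C^1$ on the big cone. Its derivative at a nef and big class $L$ is $nL^{n-1}$. For a smooth prime divisor $D$ and $a\ge 0$,
$$
\operatorname{vol}(L)-\operatorname{vol}(L-aD)\le n\int_0^a \operatorname{vol}\big((L-xD)|_D\big)\,dx. \tag{1-1}
$$

*Base loci* [ELMNP]. We write $B_-(L)$ and $B_+(L)$ for the restricted and augmented base loci. We have $L\cdot\gamma\ge0$ for every curve $\gamma\not\subset B_-(L)$, and $B_+(L+A)\subset B_-(L)$ for $A$ ample. If $L$ is proportional to a rational class, a suitable multiple of $L$ embeds the complement of $B_+(L)$.

*Intersection cohomology* [dCM]. Let $W$ be an irreducible projective variety. Then $IH^*(W,\mathbb R)$ is a module over $H^*(W,\mathbb R)$ and has a pure Hodge structure. It satisfies Poincaré duality, the hard Lefschetz theorem and the Hodge–Riemann relations. For $\dim W=4$ we use two consequences.

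- The intersection form is positive on real $(2,2)$-classes which are primitive for an ample class.
- For nef classes $a,b$, the form $x\mapsto ab\,x^2$ on $IH^{1,1}(W,\mathbb R)$ has at most one positive eigenvalue. To see this, restrict to a general complete intersection surface when $a,b$ are ample and rational, and pass to the limit.

We also use the decomposition theorem.

### 1.2. A criterion for absence of base points

**Lemma 1.2.1.** *Let $g:Y\to V$ be a surjective morphism of smooth projective varieties, with $n=\dim Y$. Let $A$ be the pull-back of an ample class, and let $Y^0$ be the preimage of a dense open subset of $V$. Let $\Delta\ge0$ be a divisor on $Y$. Assume that*

*(a) $K_Y+\Delta$ is $g$-ample, and $(Y,\Delta)$ is klt on $Y^0$;*

*(b) no rational curve $\gamma$ meeting $Y^0$ has $0<A\cdot\gamma<2n$.*

*Then $B_-(K_Y+\Delta+A)\cap Y^0=\emptyset$.*

*Proof.* Add to $\Delta$ an arbitrarily small general ample divisor. It suffices to find, for each point of $Y^0$, an effective divisor equivalent to $K_Y+\Delta+A$ which misses that point.

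Take a log resolution $Y'\to Y$. Let $\Delta'$ consist of the strict transform of the part of $\Delta$ with coefficients $<1$, and of the exceptional divisors with coefficients slightly less than $1$. Then $(Y',\Delta')$ is klt and $\Delta'$ is big. By [BCHM] this pair has an ample model over $V$. By (a), the model contains $Y^0$ as an open subset. Let $(Y_1,\Delta_1)$ be its small $\mathbb Q$-factorialization. Run a $(K_{Y_1}+\Delta_1+A)$-minimal model program with scaling. It terminates by [BCHM].

We claim that no step contracts a curve meeting $Y^0$. Otherwise, let $(Y_i,\Delta_i)$ be the first model where this happens, and let $A_i$ be the transform of $A$. Let $\gamma$ be a contracted curve meeting $Y^0$, with strict transform $\gamma'\subset Y$. Since $A$ is nef, the negativity lemma gives $A_i\cdot\gamma\ge A\cdot\gamma'$.

If $A\cdot\gamma'=0$, then $\gamma$ lies in a fiber of $g$ inside $Y^0$, and by (a) it cannot be contracted. So $A\cdot\gamma'>0$, and $K_{Y_i}+\Delta_i$ is negative on the contracted ray. By Kawamata's theorem [Ka1], in the form given in Shokurov's Appendix to [N], each component of the exceptional locus is covered by contracted rational curves with $-(K_{Y_i}+\Delta_i)\cdot\gamma\le2n$. For such a curve meeting $Y^0$,
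$$
0<A\cdot\gamma'\le A_i\cdot\gamma<-(K_{Y_i}+\Delta_i)\cdot\gamma\le2n .
$$
This contradicts (b).

So the program ends with a minimal model containing $Y^0$. The adjoint divisor is semiample on it, since the boundary is big. Transforming a general member back to $Y$, and adding the discarded part of $\Delta$, gives the required divisor. ∎

## 2. The diagonal inequality

### 2.1. Notation

Let $X$ be a Calabi–Yau 3-fold, so that $N^1(X)=H^2(X,\mathbb R)$. A *polarization* will mean a positive real multiple $\alpha$ of an ample integral class, normalized by $\alpha^3=1$. Put $\kappa=c_2(X)\cdot\alpha$. By Yau's theorem $T_X$ is $\alpha$-semistable, so $\kappa\ge0$. We denote by $S\subset X$ a general very ample surface whose class is a large multiple of $\alpha$.

Let $p:P\to X$ be the bundle of lines in $T_X$. Let $\xi$ be its tautological class, with $p_*\mathcal O(k\xi)=\operatorname{Sym}^k\Omega_X$. Then
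$$
K_P=-3\xi,\qquad \xi^2\alpha^3=1,\qquad p_*\xi^3=0,\qquad \xi^4\alpha=-\kappa. \tag{2-1}
$$
Let $g:Y\to X\times X$ be the blow-up of the diagonal. Its exceptional divisor is $E\cong P$, with $E|_E=-\xi$ and $K_Y=2E$. Write $\alpha_j=p_j^*\alpha$ for the two pull-backs of $\alpha$, and put
$$
h=\alpha_1+\alpha_2,\qquad \beta_t=h-tE .
$$
For a class $f$ of complementary degree pulled back from $X\times X$, we have
$$
fE=fE^2=fE^4=0,\qquad fE^3=\int_X f|_{\mathrm{diagonal}},\qquad \alpha_jE^5=-\kappa. \tag{2-2}
$$

**Definition 2.1.1.** The class $\beta_t$, $t>0$, is *good* if $B=B_+(\beta_t)$ satisfies:

(a) $\dim p(B\cap E)\le1$;

(b) $\dim B\le4$, and each 4-dimensional component of $B$ is the strict transform of $C\times X$ or $X\times C$ for some curve $C$.

### 2.2. The inequality

**Theorem 2.2.1.** *If $\beta_t$ is good and $\alpha/t$ is a rational class, then*
$$
\rho(X)\le \frac4{t^3}+\frac\kappa t .
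$$

*Proof.* Put $r=\rho(X)-1$. By the Hodge index theorem there are classes $e_1,\dots,e_r\in H^2(X,\mathbb R)$ with $e_i\alpha^2=0$ and $e_ie_j\alpha=-\delta_{ij}$. Define
$$
\pi=\sum_i p_1^*e_i\cdot p_2^*e_i,\qquad
u=\pi-\alpha_2^2-\frac2{t^2}\,\alpha_1E-\frac1t\,E^2 .
$$
For $f\in H^8(Y)$ write $\langle f\rangle=f\cdot\alpha_1\cdot\beta_t$. Among the four classes occurring in $u$, formula (2-2) gives the products
$$
\langle\pi^2\rangle=r,\qquad \langle\pi E^2\rangle=tr,\qquad \langle\alpha_2^2E^2\rangle=-t,
$$
$$
\langle\alpha_1^2E^2\rangle=-t,\qquad \langle\alpha_1E^3\rangle=2,\qquad \langle E^4\rangle=t\kappa .
$$
All their other products vanish. Therefore
$$
\langle u^2\rangle=\frac4{t^3}+\frac\kappa t-r-2. \tag{2-3}
$$
We must prove that $\langle u^2\rangle\ge-1$.

Let $Y_S\subset Y$ be the preimage of $S\times X$, and put $B_S=B\cap Y_S$. Choose a multiple of $\beta_t$ which embeds $Y\setminus B$. Let $W\subset Y_S$ be cut out by a general member of this linear system. Since $B_S$ has codimension at least $2$ in $Y_S$, the variety $W$ is an irreducible 4-fold, smooth outside $B_S$. Integration over $W$ is a positive multiple of $\langle\ \rangle$. We use the same normalization on $IH^*(W)$.

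*Step 1. In $H^6(W,\mathbb R)$ we have*
$$
\alpha_1u=0,\qquad \alpha_2u=\alpha_2^2(\alpha_1-\alpha_2). \tag{2-4}
$$

The Lefschetz theorem for a general hyperplane section of a smooth quasi-projective variety [GM, Part II, 1.2] gives
$$
H^2(Y_S)=H^2(Y_S\setminus B_S)=H^2(W\setminus B_S).
$$
The last group is the Borel–Moore homology of $W\setminus B_S$ in degree $6$. Hence $H_6(W)$ is spanned by the classes $\eta\cap[W]$ with $\eta\in H^2(Y_S)$, and by 3-dimensional components of $B_S$. We check (2-4) on both kinds of classes.

For $f\in H^4(X\times X)$, formula (2-2) gives
$$
\langle uf\rangle=\int_{X\times X}(\pi-\alpha_2^2)f\alpha_1h+\int_X\alpha\, f|_{\mathrm{diagonal}} .
$$
This is $1$ for $f=\alpha_2^2$. It is $0$ for $f=\alpha_1^2$, $f=\alpha_1\alpha_2$ and $f=\alpha_j\,p_k^*e_i$. Also $\langle u\alpha_jE\rangle=2/t-2/t=0$. On the other side, $\alpha_2^2(\alpha_1-\alpha_2)$ pairs to $1$ with $\alpha_2$, and to $0$ with $\alpha_1$, $p_k^*e_i$ and $E$. So (2-4) holds against all $\eta\in H^2(Y)$.

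The space $H^2(Y_S)$ is spanned by $H^2(Y)$ and $H^2(S)$. Let $\theta$ be the difference of the two sides of either equation in (2-4). We have just shown that $p_{1*}(\theta\beta_t)\in H^2(X)$ lies in the kernel of the non-degenerate form $(x,y)\mapsto xy\alpha$. So this class is zero, which settles $\eta\in H^2(S)$.

A 3-dimensional component $F$ of $B_S$ is the strict transform of $\{y\}\times X$ or of $S\times C$. The set $F\cap E$ lies over finitely many points of $X$, so $\alpha_jE\cdot F=0$. Thus we may replace $u$ by $\pi-\alpha_2^2$. On $\{y\}\times X$ the equations (2-4) read $0=0$ and $-1=-1$. On $S\times C$ all terms vanish, because $e_i\alpha\cdot S=0$. This proves (2-4).

*Step 2. The map $h^2:IH^2(W)\to IH^6(W)$ is bijective.*

The class $h$ is ample on $g(W)$. The map $W\to g(W)$ is an isomorphism outside $E$. By Definition 2.1.1(a), over the complement of finitely many points, $W$ is smooth along $E$ and $W\cap E\to S$ has 1-dimensional fibers. There the map is semismall.

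By the decomposition theorem, $Rg_*IC_W$ is the sum of a semisimple perverse sheaf and of shifted skyscraper sheaves. The fibers of $g$ have codimension at least $2$ in $W$. By the cosupport condition for $IC_W$, no non-zero class of $IH^2(W)$ is supported on a fiber. So the skyscraper sheaves contribute nothing to $IH^2(W)$. Hard Lefschetz for the perverse summand shows that $h^2$ is injective, and duality shows that it is bijective.

*Step 3.* By Step 2, the map $h:IH^4\to IH^6$ is surjective. Its kernel is therefore the limit of the primitive subspaces of the ample classes $h-\epsilon E$ as $\epsilon\to0$. So real $(2,2)$-classes in this kernel have non-negative square.

Choose $x\in IH^{1,1}(W,\mathbb R)$ with $h^2x=hu$. Then $u-hx$ lies in the kernel, and
$$
\langle u^2\rangle\ge q:=\langle h^2x^2\rangle .
$$
By (2-4), $h^2x=\alpha_2^2(\alpha_1-\alpha_2)$. On $W$ we have $\alpha_1^3=\alpha_2^4=0$ and $\langle\alpha_1^2\alpha_2^2\rangle=\langle\alpha_1\alpha_2^3\rangle=1$. Put $a=\langle\alpha_1^2\alpha_2x\rangle$ and $b=\langle\alpha_1\alpha_2^2x\rangle$. Pairing the equation for $h^2x$ with $\alpha_1$ and with $x$ gives
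$$
2a+b=0,\qquad \langle\alpha_2^2(\alpha_1-\alpha_2)x\rangle=q .
$$

Each of the forms defined by $\alpha_1^2$, $\alpha_1\alpha_2$ and $\alpha_2^2$ has at most one positive eigenvalue. Project $x$ orthogonally to $\mathbb R\alpha_2$ for the first form, and to $\mathbb R\alpha_1+\mathbb R\alpha_2$ for the other two. Each of these subspaces is non-degenerate and contains a positive vector, so its orthogonal complement is negative semidefinite. We get
$$
\langle\alpha_1^2x^2\rangle\le a^2,\qquad
\langle\alpha_1\alpha_2x^2\rangle\le2ab-a^2,\qquad
\langle\alpha_2^2x^2\rangle\le b^2-q^2 .
$$
Adding these with weights $1,2,1$ gives $q\le-5a^2-q^2$. Hence $q\ge-1$, and (2-3) finishes the proof. ∎

## 3. Polarizations without divisors of small degree

Let $\mathcal E(X)$ be the set of non-zero integral pseudoeffective classes in $N^1(X)$. We call a polarization $\alpha$ *$\Lambda$-sparse* if $\alpha^2\cdot D\ge\Lambda$ for all $D\in\mathcal E(X)$.

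In Sects. 3.1–3.3 we assume that $\rho(X)>21$ and that $\alpha$ is $\Lambda$-sparse. The words "$\Lambda$ is large" mean that $\Lambda$ exceeds a bound depending only on the indicated parameter, and never on $X$ or $\alpha$.

Since $\rho(X)>21$, no finite étale cover of $X$ is an abelian 3-fold or the product of a K3 surface and an elliptic curve. By [Be], the Ricci-flat metrics on $X$ have holonomy $SU(3)$.

We denote by $\Gamma\subset S$ a general complete intersection of two large multiples of $\alpha$. By the Mehta–Ramanathan theorem, $T_X|_\Gamma$ is semistable of degree $0$, so it and its dual are nef. Let $P_S$ and $P_\Gamma$ be the preimages of $S$ and $\Gamma$ in $P$, and put
$$
\zeta_s=\xi+s\alpha .
$$
On $P_\Gamma$ the class $\xi$ is nef, and $\zeta_s$ is ample for $s>0$.

### 3.1. Subvarieties and multiplicities in $P$

Let $P^\vee$ be the bundle of lines in $\Omega_X$, with tautological class $\xi^\vee$.

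**Lemma 3.1.1.** *Let $Z\subsetneq P$ be an irreducible subvariety of dimension $d$ with $\dim p(Z)\ge2$. Then $\xi^{d-2}\alpha^2\cdot Z\ge\Lambda$. The same holds in $P^\vee$.*

*Proof.* If $p(Z)$ is a surface, this number is a positive integer multiple of $\alpha^2\cdot p(Z)$. So assume that $p(Z)=X$.

Let $d=4$ and write $Z\sim k\xi+p^*D$ with $k>0$. Then $\xi^2\alpha^2Z=\alpha^2D$, and $\mathcal O(-D)$ embeds in $\operatorname{Sym}^k\Omega_X$. Since $K_X$ is pseudoeffective, every torsion-free quotient of a tensor power of $\Omega_X$ has pseudoeffective determinant [CP]. Hence $D$ is pseudoeffective.

If $D\equiv0$, the Bochner principle gives a non-zero parallel section of $\operatorname{Sym}^k\Omega$ on a finite étale cover. This is impossible for holonomy $SU(3)$. So $D\in\mathcal E(X)$. The same argument works in $P^\vee$, because $T_X=\wedge^2\Omega_X$.

Let $d=3$. The incidence divisor in $P\times_XP^\vee$ has class $\xi+\xi^\vee$. Restrict it to $Z\times_XP^\vee$ and push it forward to $P^\vee$. We get an effective divisor of class $k\xi^\vee+D$, with $k>0$ and $D=p_*(\xi\cdot Z)$. As above, $D\in\mathcal E(X)$, so $\xi\alpha^2Z=\alpha^2D\ge\Lambda$. The case of $P^\vee$ is symmetric. ∎

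**Lemma 3.1.2.** *Let $\epsilon>0$ and let $\Lambda$ be large in terms of $\epsilon$. If $\Theta\equiv\zeta_s$ is effective and $s\le6$, then the set $\{z\in P:\operatorname{mult}_z\Theta\ge\epsilon\}$ has image of dimension at most $1$ in $X$.*

*Proof.* We only use that $7\zeta_1-\Theta$ is ample on $P_\Gamma$. So we may assume that $\epsilon$ and the coefficients of $\Theta$ are rational.

Put $Z_j=\{\operatorname{mult}\Theta\ge j\epsilon/4\}$ for $1\le j\le4$. Suppose that a component of $Z_4$ has image of dimension at least $2$. Extend it to an increasing chain of components of $Z_4,Z_3,Z_2,Z_1$. Their dimensions lie between $2$ and $4$. So some member $Z$ of the chain is a component of both $Z_j$ and $Z_{j+1}$. Let $l$ be its codimension.

Take $m$ large and divisible, and put $k=j\epsilon m/4-1$. Let $I$ be the vanishing ideal of the $k$-jet of an equation of $m\Theta$. Its zero set is $Z_j$, and it has order at least $\epsilon m/4$ along $Z$. It is a quotient of the dual jet bundle, which has a filtration with quotients
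$$
\operatorname{Sym}^iT_P\otimes\mathcal O(-m\Theta),\qquad 0\le i\le k .
$$

On $P_\Gamma$ the bundle $T_P$ is nef, since it is an extension of $p^*T_X$ by a quotient of $p^*T_X\otimes\mathcal O(\xi)$. Choose a line bundle $M$ on $P_\Gamma$ such that $M-7m\zeta_1$ and $8m\zeta_1-M$ are nef. For large $m$, Griffiths' vanishing theorem shows that all the above quotients, restricted to $P_\Gamma$ and twisted by $M$, are $0$-regular for a fixed very ample bundle. Hence $I\mathcal O_{P_\Gamma}\otimes M$ is globally generated.

For general $\Gamma$, the components of $Z\cap P_\Gamma$ are components of $Z_j\cap P_\Gamma$ of codimension $l$. The refined Bézout theorem [F, 12.3] gives
$$
(\epsilon m/4)^l\,M^{3-l}\cdot(Z\cap P_\Gamma)\le M^3 .
$$
Since $\zeta_1^3\alpha^2=3$, this bounds $\zeta_1^{3-l}\alpha^2Z$ in terms of $\epsilon$. But $\zeta_1^{3-l}\alpha^2Z\ge\xi^{3-l}\alpha^2Z\ge\Lambda$ by Lemma 3.1.1. This is a contradiction for large $\Lambda$. ∎

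### 3.2. Volumes

Put
$$
w(s)=\operatorname{vol}(\zeta_s),\qquad s_0=\inf\{s:\zeta_s\text{ is big}\},\qquad t_0=\sup\{t:\beta_t\text{ is big}\}.
$$
If $S\equiv\lambda\alpha$, put $w_S(s)=\lambda^{-1}\operatorname{vol}(\zeta_s|_{P_S})$. The similarly normalized volume on $P_\Gamma$ is $\max(3s,0)$. Applying (1-1) twice, we find that $s_0\ge0$ and
$$
w_S(s)\le6s^2,\qquad w(s)\le5\int_{s_0}^sw_S(x)\,dx\le10s^3\qquad(s\ge s_0). \tag{3-1}
$$
We have $h^6=20$ and $\beta_\tau|_E=\tau\zeta_{2/\tau}$. So (1-1) also gives
$$
\operatorname{vol}(\beta_t)\ge20-6\int_0^t\tau^5w(2/\tau)\,d\tau\ge20-160\min(t,2/s_0)^3. \tag{3-2}
$$
The left side vanishes at $t=t_0$. Therefore
$$
t_0\ge1/2,\qquad s_0\le4. \tag{3-3}
$$

**Lemma 3.2.1.** *If $\Lambda$ is large, then $X$ contains only finitely many rational curves of $\alpha$-degree less than $1/5$.*

*Proof.* Otherwise there is a family of such curves sweeping out a surface. Let $f:\mathbb P^1\to X$ be the normalization of a general member. Write $f^*T_X=\bigoplus\mathcal O(a_i)$ with $a_1\ge a_2\ge a_3$. Then $a_1\ge2$ and $a_3=-a_1-a_2$. Also $a_2\ge0$, because the curve moves.

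The summand $\mathcal O(a_1)$ defines a lift $\tilde f:\mathbb P^1\to P$ with $\deg\tilde f^*\xi=-a_1$. The bundle $\tilde f^*\Omega_P$ has a filtration by line bundles of degrees $-a_1,-a_2,-a_3,\ a_1-a_2,\ a_1-a_3$. All these degrees are at most $3a_1$.

By (3-3) there is an effective $\mathbb Q$-divisor $\Theta\equiv\zeta_s$ with $4<s<5$. Its degree on $\tilde f$ is less than $1-a_1\le-a_1/2$. Let $\mu$ be its multiplicity at a general point of $\tilde f(\mathbb P^1)$. The initial form of an equation of $m\Theta$ is a non-zero section of $\tilde f^*(\operatorname{Sym}^{m\mu}\Omega_P\otimes\mathcal O(m\Theta))$. Hence $3a_1\mu\ge a_1/2$, so $\mu\ge1/6$. The curves sweep out a surface, and this contradicts Lemma 3.1.2. ∎

**Lemma 3.2.2.** *Let $0<\delta<1$ and let $\Lambda$ be large in terms of $\delta$. Then $\kappa\le6(s_0+\delta)^2$, and for all $s\ge0$,*
$$
w(s)\le\varphi(s)+750\,\delta,\qquad\text{where}\quad \varphi(s)=5\int_0^s\max(6x^2-\kappa,0)\,dx .
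$$

*Proof.* Put $s'=s_0+\delta/2$ and take an effective $\Theta\equiv\zeta_{s'}$. By (3-3) we can choose $N>3$, depending only on $\delta$, with $(Ns'+50)/(N-3)\le s_0+\delta$.

By Lemmas 3.1.2 and 3.2.1 there is a closed set $C\subset X$ of dimension at most $1$ with two properties. It contains all rational curves of degree less than $1/5$. Over its complement $N\Theta$ has multiplicity less than $1$, so $(P,N\Theta)$ is klt there.

Apply Lemma 1.2.1 to $p:P\to X$ with $\Delta=N\Theta$ and $A=50\alpha$. It gives $B_-(\zeta_s)\subset p^{-1}(C)$ for $s\ge s_0+\delta$. The set $S\cap C$ is finite and $\xi$ is ample on the fibers of $p$. So $\zeta_s$ is nef on $P_S$, and
$$
w_S(s)=\zeta_s^4\alpha=6s^2-\kappa\ge0\qquad(s\ge s_0+\delta).
$$
On $[s_0,s_0+\delta]$ we have $w_S\le150$. Now use (3-1). ∎

### 3.3. Base loci on $Y$

Put $T=\min(t_0,1)$. For $0<t<T$, the class $\beta_t$ has an effective representative not containing $E$. Indeed, remove $E$ from any effective representative, and take a convex combination of the result with a general representative of $h$. Restricting to $E$ shows that
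$$
s_0\le2/T. \tag{3-4}
$$

**Lemma 3.3.1.** *Let $0<\delta<1/20$. There is $\epsilon=\epsilon(\delta)>0$ such that the following holds when $\Lambda$ is large in terms of $\delta$. Let $1/3\le t\le1$, and let $\Theta\equiv\beta_t$ be effective and not contain $E$. Put $M=\{\operatorname{mult}\Theta\ge\epsilon\}$. Then there is a closed set $C\subset X$ of dimension at most $1$ such that $p(M\cap E)\subset C$ and*
$$
B_+(\beta_{t-\delta})\subset M\cup g^{-1}(C\times X\cup X\times C).
$$

*Proof.* Choose $N>62/\delta$ and put $\epsilon=1/N$. Apply Lemma 3.1.2 to $t^{-1}\Theta|_E\equiv\zeta_{2/t}$. It shows that $\dim p(M\cap E)\le1$. Let $C$ be the union of $p(M\cap E)$ and the curves of Lemma 3.2.1.

Let $Y^0$ be the complement of $M\cup g^{-1}(C\times X\cup X\times C)$. It is a union of fibers of $g$, and $(Y,N\Theta)$ is klt on it. No rational curve $\gamma$ meeting $Y^0$ has $0<h\cdot\gamma<1/5$. So Lemma 1.2.1 applies with $\Delta=N\Theta$ and $A=60h$. It gives $B_-(\beta_{t'})\cap Y^0=\emptyset$, where
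$$
t'=\frac{Nt-2}{N+60}>t-\delta .
$$
Finally, $\beta_{t-\delta}$ is a convex combination of $\beta_{t'}$ and an ample class $\beta_\tau$ with $\tau>0$ small. ∎

**Proposition 3.3.2.** *Let $0<\delta<1/20$ and let $\Lambda$ be large in terms of $\delta$. Then $\beta_t$ is good for $1/3\le t<T-2\delta$.*

*Proof.* A prime divisor on $X\times X$ has class $p_1^*D_1+p_2^*D_2$, where $D_1,D_2$ are effective integral classes, not both zero. Its degree with respect to $h^5$ is at least $10\Lambda$. Hence its coefficient in any effective representative of $h$ is at most $2/\Lambda$. We may assume that $2/\Lambda<\epsilon$.

Apply Lemma 3.3.1 to $\beta_{t+2\delta}$. We see that $B_+(\beta_{t+\delta})$ has no divisorial component, and that it meets $E$ only over a set of dimension at most $1$. The same then holds for its subset $B_+(\beta_t)$.

Let $\gamma$ be an irreducible curve through a general point $x\in X$. The strict transform of $\{x\}\times\gamma$ meets $E$ over $x$, so it is not contained in $B_+(\beta_t)$. Therefore
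$$
\alpha\cdot\gamma\ge t\ge1/3. \tag{3-5}
$$

Suppose now that $B_+(\beta_t)$ has a 4-dimensional component not allowed by Definition 2.1.1(b). It does not lie in $E$. Its image $Z\subset X\times X$ is a 4-fold, and both projections of $Z$ have dimension at least $2$.

Take two effective representatives $\Theta,\Theta'$ of $\beta_{t+\delta}$ which have no common component and do not contain $E$. By Lemma 3.3.1, both have multiplicity at least $\epsilon$ along $Z$. Intersecting their images in $X\times X$ gives
$$
h^4\cdot Z\le20/\epsilon^2. \tag{3-6}
$$
If one projection of $Z$ is a surface, then its general fiber is also a surface. In that case $\alpha_1^2\alpha_2^2Z\ge\Lambda^2$, contrary to (3-6). So both projections are surjective.

Let $\tilde Z$ be a resolution of $Z$, and let $\mathcal N\subset p_1^*\Omega_X\oplus p_2^*\Omega_X$ be the saturated conormal sheaf on $\tilde Z$. It has rank $2$. It maps injectively to $p_1^*\Omega_X$, because $p_2$ is generically submersive. We measure degrees on $\tilde Z$ by the movable class $\alpha_1^2h$. Below, $C_1$ denotes a constant depending only on $\delta$.

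Round the coefficients of $g_*\Theta$ slightly upwards to get a $\mathbb Q$-divisor $\Theta''$ with $2h-\Theta''$ ample. Let $\mu\ge\epsilon$ be its multiplicity along $Z$. For divisible $m$, its initial form gives a non-zero map
$$
\mathcal O(-m\Theta'')\longrightarrow(\operatorname{Sym}^{m\mu}\mathcal N)^{**}.
$$
Maximal slopes are additive under tensor products [GKP]. So (3-6) gives $\mu_{\max}(\mathcal N)\ge-C_1$.

The determinant of the maximal destabilizing subsheaf of $\mathcal N$ has degree at least $-2C_1$. It maps non-trivially to $p_1^*\Omega_X$ or to $\wedge^2p_1^*\Omega_X=p_1^*T_X$. After blowing up $\tilde Z$, it defines a morphism $\psi$ over $X$ from $\tilde Z$ to $P^\vee$ or $P$. Let $L$ be the pull-back of the tautological class. Then
$$
L\alpha_1^2h\le2C_1 .
$$
The class $L$ is nef on the irreducible surface $p_1^{-1}(\Gamma)\subset\tilde Z$. By (3-5) we have $h^2\alpha_1^2\ge2\alpha_1^3\alpha_2\ge2/3$ on $\tilde Z$. So the Hodge index theorem on this surface gives
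$$
L^2\alpha_1^2\le6C_1^2 .
$$

If $\dim\psi(\tilde Z)=4$, then $L^2\alpha_1^2\ge\Lambda$ by Lemma 3.1.1. Otherwise $\dim\psi(\tilde Z)=3$. Then the general fibers of $\psi$ are curves whose second projections cover a dense subset of $X$. Lemma 3.1.1 and (3-5) give $L\alpha_1^2h\ge L\alpha_1^2\alpha_2\ge\Lambda/3$. Both cases are impossible for large $\Lambda$. ∎

### 3.4. Basic Theorem

**Basic Theorem 3.4.1.** *There is an absolute constant $\Lambda_0$ with the following property. Let $X$ be a Calabi–Yau 3-fold with $\rho(X)>58$, and let $H$ be an ample integral divisor. Then there is a non-zero integral pseudoeffective class $D$ with*
$$
H^2\cdot D<\Lambda_0\,(H^3)^{2/3}.
$$

*Proof.* Otherwise there are 3-folds $X_i$ with $\rho(X_i)\ge59$ and $\Lambda_i$-sparse polarizations, where $\Lambda_i\to\infty$. Choose $\delta_i\to0$ so slowly that Lemma 3.2.2 and Proposition 3.3.2 apply to $X_i$ with $\delta=\delta_i$, for all large $i$.

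We have $T_i\in[1/2,1]$ and $\kappa_i\in[0,150]$. Passing to a subsequence, assume that $T_i\to T$ and $\kappa_i\to\kappa$. Apply Theorem 2.2.1 with a suitable $t\in(T_i-3\delta_i,T_i-2\delta_i)$. In the limit,
$$
59\le\frac{4+\kappa T^2}{T^3}. \tag{3-7}
$$
Lemma 3.2.2 and (3-4) give $\kappa T^2\le24$. Write $\kappa T^2=6x^2$ with $0\le x\le2$.

If $T=1$, the right side of (3-7) is at most $28$. So $T<1$, and $\operatorname{vol}(\beta_{T_i})=0$ for large $i$. For $s\ge\sqrt{\kappa/6}$ we have
$$
\varphi(s)=10s^3-5\kappa s+\tfrac{10}3\kappa\sqrt{\kappa/6}.
$$
Thus (3-2) and Lemma 3.2.2 give, in the limit,
$$
20\le6\int_0^T\tau^5\varphi(2/\tau)\,d\tau=T^3\,(160-72x^2+20x^3).
$$
Combining this with (3-7), we obtain
$$
59\le F(x):=\frac{(4+6x^2)(160-72x^2+20x^3)}{20}=32+33.6x^2+4x^3-21.6x^4+6x^5 .
$$
The cubic $F'(x)/x=67.2+12x-86.4x^2+30x^3$ has one negative root, one root in $(1.34,1.35)$, and one root greater than $2$. So the maximum of $F$ on $[0,2]$ is attained in $(1.34,1.35)$. On that interval $F<58.3$. This is a contradiction. ∎

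## 4. Application to finiteness of Calabi–Yau 3-folds

### 4.1. Reminding

A flop of a Calabi–Yau 3-fold is again a smooth Calabi–Yau 3-fold [Ko]. Flops preserve the lattice in $N^1$, the pseudoeffective cone and the volume. Every big class in the closed movable cone becomes nef after finitely many flops [Ka2].

A pseudoeffective class has a divisorial Zariski decomposition [Na]. It is the sum of an effective divisor and of a class in the closed movable cone which has the same volume.

We use two theorems of Birkar [Bi, Corollaries 1.4 and 1.6] on projective klt varieties $V$ of fixed dimension with $K_V\equiv0$.

- There is an integer $m$, depending only on the dimension, such that $|mN|$ is birational for every nef and big integral Weil divisor $N$ on $V$.
- For each $v$, the varieties $V$ which carry such an $N$ with $\operatorname{vol}(N)\le v$ form a bounded family.

### 4.2. Choice of a polarization

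**Lemma 4.2.1.** *Let $X$ be a Calabi–Yau 3-fold of Picard number $\rho$, and let $v>(\rho\Lambda)^3$. Assume that every big integral divisor on $X$ has volume at least $v$. Then some 3-fold obtained from $X$ by flops has a $\Lambda$-sparse polarization.*

*Proof.* Let $\mathcal M\subset N_1(X)$ be the cone dual to the pseudoeffective cone. For $\gamma\in\mathcal M$ put
$$
I(\gamma)=\inf\{\gamma\cdot L:\operatorname{vol}(L)\ge1\}.
$$
Consider the closed convex set
$$
\mathcal P=\{\gamma:\gamma\cdot D\ge1\text{ for all }D\in\mathcal E(X)\}\subset\mathcal M .
$$
It contains $A^2$ for an ample integral class $A$, and it contains no line. So it has an extreme point $\gamma$. We claim that $I(\gamma)<1/\Lambda$.

Suppose first that $\gamma$ lies in the interior of $\mathcal M$. Near $\gamma$ the set $\mathcal P$ is defined by finitely many of its inequalities. Hence there are linearly independent $D_1,\dots,D_\rho\in\mathcal E(X)$ with $\gamma\cdot D_i=1$. Their sum is big, so $I(\gamma)\le\rho/v^{1/3}<1/\Lambda$.

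Suppose next that $\gamma\cdot\eta=0$ for a pseudoeffective class $\eta\ne0$. Since $\gamma$ is positive on every prime divisor, the Zariski decomposition shows that $\eta$ lies in the closed movable cone. For a movable class $M$ we have $\operatorname{vol}(A+M)\ge3A^2M$, as one sees by resolving a linear system without fixed components. By continuity, $\operatorname{vol}(A+k\eta)\ge3kA^2\eta$, which tends to infinity with $k$. But $\gamma\cdot(A+k\eta)$ is constant. So $I(\gamma)=0$, and the claim is proved.

Add to $\gamma$ a small positive multiple of $A^2$. The new class $\gamma$ lies in $\mathcal P$ and in the interior of $\mathcal M$, and still $I(\gamma)<1/\Lambda$. The infimum $I(\gamma)$ is now attained at a class $\alpha$ of volume $1$. By minimality, the effective part of the Zariski decomposition of $\alpha$ is zero. So after flops we may assume that $\alpha$ is nef.

The Lagrange condition at $\alpha$ is $\alpha^2=\gamma/I(\gamma)$. Hence $\alpha^2-\Lambda\gamma$ lies in the interior of $\mathcal M$. This remains true when $\alpha$ is replaced by a sufficiently close polarization. That polarization is $\Lambda$-sparse, because $\gamma\in\mathcal P$. ∎

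### 4.3. Proofs of Theorems 0.1 and 0.1′

Let $\rho=\rho(X)>58$. By Basic Theorem 3.4.1, no 3-fold obtained from $X$ by flops has a $\Lambda_0$-sparse polarization. By Lemma 4.2.1, $X$ has a big integral divisor $N$ with
$$
\operatorname{vol}(N)<c\rho^3,\qquad c=(\Lambda_0+1)^3 .
$$

The ample model of $N$ exists by [BCHM]. It has canonical singularities and trivial canonical class. Applying the first theorem of Birkar on this model, we see that $|mN|$ is birational for an absolute constant $m$.

The moving part of $|mN|$ is a big movable integral divisor of volume at most $cm^3\rho^3$. It is nef on a smooth 3-fold $X'$ obtained from $X$ by flops. By the second theorem of Birkar, for fixed $\rho$ the 3-folds $X'$ form a bounded family. Stratifying its base gives finitely many smooth projective families. This proves Theorem 0.1.

By [X, Theorem 1.1], only finitely many values of $\rho$ occur. This proves Theorem 0.1′. ∎

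## 5. Concluding remarks

By Theorem 0.1′, every invariant preserved by flops and by smooth deformations takes finitely many values on Calabi–Yau 3-folds with $\rho>58$. Examples are the fundamental group and the torsion subgroup of $H^3(X,\mathbb Z)$.

We have not solved the whole finiteness problem. If there are infinitely many families up to flops, then all but finitely many have $\rho\le58$, and the argument does not exclude this. The number $58$ comes from the estimates of Sect. 3.4, and we have no reason to think it is sharp.

We also do not prove that $\rho>58$ forces a fibration, which would answer [N, Question 6.1] in this range. Theorem 0.1′ gives the finiteness statement for which that question was posed.
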